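\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bd}{\boldsymbol{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\title{Nearly optimal mixing of the switch chain\\ for uniform random graphs with arbitrary degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the switch chain on simple graphs mixes in $O(m^2\log^{12}n)$ steps for every graphical degree sequence with $n$ vertices and $m$ edges. Some degree sequences need order $m^2\log n$ steps, so this determines the worst-case mixing time up to logarithmic factors. For the version of the chain that proposes four vertices, it lowers the known bound $2n^8$ to $O(n^4\log^{12}n)$. The result follows from a logarithmic Sobolev inequality for the uniform random graph that needs no assumption on the degrees.
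\end{abstract}

\section{Introduction}

To judge whether a network has many triangles, one compares it with a uniformly random simple graph with the same degrees. For power-law degrees with exponent in $(2,3)$, Gao, van der Hofstad, Southwell and Stegehuis~\cite{GHSS} computed the triangle count and the clustering curve of this null model by a switching argument. Such arguments need almost all proposed switchings to be valid, which fails for general degree sequences. For an observed network the null model is therefore simulated, usually by applying random switchings many times. The question is how many are needed.

The conjecture of Kannan, Tetali and Vempala~\cite{KTV} asserts that polynomially many always suffice. It was proved for regular graphs~\cite{CDG} and for stable families of degree sequences~\cite{AK,EGMMSS}, which include power laws~\cite{GG}. Sharp or nearly sharp bounds are known when the degrees are small~\cite{TY,Rob}. In 2026, Fu, Qin and Wang~\cite{FQW} proved the conjecture for bipartite graphs, and OpenAI~\cite{OAI} proved it for simple graphs, with the bound $2n^8$.

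Both general results rest on a spectral gap. Passing from a gap to a mixing time costs the logarithm of the number of graphs, which can be of order $n^2$. In this paper we remove this loss, up to logarithms, and so find the correct exponent.

The proof is organized around the slack in the Erd\H{o}s--Gallai inequalities. Where the slack is small, the graph splits into independent pieces once a few vertex pairs are revealed. We show that every outcome for these pairs is reasonably likely, unless the graph admits many switchings. Where the slack is at least $K$, the chain relaxes about $K$ times faster than in the worst case. Together these facts allow us to halve any degree sequence at a polylogarithmic cost in the log-Sobolev constant.

\paragraph{Notation.}
Let $[n]=\{1,\dots,n\}$, and write $i\sim j$ for adjacency. The letters $c,C$ denote positive absolute constants that may change from line to line. Expectations, inner products and norms refer to the uniform measure, and $\Ent(f)=\E[f\log f]-\E f\log\E f$.

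\subsection{Uniform random graphs and switchings}
Let $\bd=(d_1,\dots,d_n)$ be graphical, with $n\ge4$ and $m=\frac12\sum_vd_v\ge2$. Let $\cG(\bd)$ be the set of its simple realizations on $[n]$. For disjoint vertex pairs $e,f$, the \emph{switching} $T_{ef}=T_{fe}$ toggles the four pairs between $e$ and $f$ if the edges among them form a perfect matching, and does nothing otherwise. We call $e$ and $f$ its \emph{diagonals}. Summing over all switchings, put
\[
L=\sum_T(I-T),\qquad \cE(g)=\ip{g}{Lg}=\tfrac12\sum_T\E(g-Tg)^2 .
\]
The \emph{switch chain} picks two distinct edges and one of the two other ways to pair their ends, all uniformly. If the replacement gives a simple graph, it is made with probability $1/2$. The transition operator is $I-L/(2m(m-1))$. We write $t_{\rm mix}(\varepsilon)$ for the total variation mixing time from the worst starting graph.

\subsection{Outline}
Section~\ref{sec:results} states the results. Section~\ref{sec:switch} proves the switching estimate for large slack, and Section~\ref{sec:defect} treats small slack. Theorem~\ref{thm:lsi} is proved in Section~\ref{sec:lsi} and Theorem~\ref{thm:mix} in Section~\ref{sec:mix}. Section~\ref{sec:conc} concludes.

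\section{Main results}\label{sec:results}

\subsection{Mixing time}
\begin{theorem}[Mixing time]\label{thm:mix}
For every graphical degree sequence and every $\varepsilon\in(0,1/2)$,
\[
t_{\rm mix}(\varepsilon)\le Cm^2\big(\log^{12}n+\log(1/\varepsilon)\big).
\]
Whenever $4$ divides $n$, there is a degree sequence with $m\ge cn^2$ and $t_{\rm mix}(1/4)\ge cm^2\log n$.
\end{theorem}

\emph{Comparison with the previous bound.}
The chain in~\cite{OAI} proposes four vertices instead of two edges, and has transition operator $I-L/(12\binom n4)$. For this chain our proof gives $O(n^4\log^{12}n)$ steps, and the same example needs $cn^4\log n$ steps.

\subsection{Logarithmic Sobolev inequality}
\begin{theorem}[Log-Sobolev inequality]\label{thm:lsi}
For every graphical $\bd$ and every $u:\cG(\bd)\to\mathbb R$,
\[
\Ent(u^2)\le C\log^{11}n\;\cE(u).
\]
\end{theorem}

\emph{Expansion of rare properties.}
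Apply the theorem to an indicator. It shows that a uniform graph from any set $\mathcal A\subseteq\cG(\bd)$ has, on average, at least $c\log(1/\Prob(\mathcal A))/\log^{11}n$ switchings that leave $\mathcal A$.

\emph{Relation to earlier methods.}
We use the variance inequality of~\cite{OAI}, stated in~\eqref{eq:gap}, which builds on~\cite{FQW} and on Caputo's method of squaring the generator~\cite{Cap}. Our analysis of two disjoint pairs starts from the case distinction in~\cite{OAI}, and Lemma~\ref{lem:slice} refines the slice comparison made there. The new point is that the mixed form $\ip{Lg}{Hg}$ detects the Erd\H{o}s--Gallai slack. Splitting at zero slack was used for the switch chain in~\cite{EMT}, and sequences close to such splittings were studied in~\cite{EGMMS}. For recursive bounds on log-Sobolev constants see~\cite{JSTV}.

\section{Switching estimates}\label{sec:switch}

\paragraph{Slack.}
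Assume $d_1\ge\dots\ge d_n$. For $A,B\subseteq[n]$, a \emph{defect} of $(A,B)$ is an ordered pair $i\ne j$ such that either $i\in A$, $j\notin B$, $i\sim j$, or $i\notin A$, $j\in B$, $i\not\sim j$. Every realization has
\[
\textstyle\sum_Ad_v-\sum_Bd_v+|A^c||B|-|B\setminus A|
\]
defects, and $(B^c,A^c)$ has the same number. The \emph{slack} $\sigma(z)$ is the minimum of this number over all $(A,B)$ with $|B|=z$.

Let $\kappa=\max\{v:d_v\ge v-1\}$. Call $v$ a \emph{hub} if $v\le\kappa$, and \emph{low} otherwise. Let $M$ be the adjacency matrix, with diagonal entry $1$ at hubs and $0$ elsewhere. Its row sums $\rho_v$ are nonincreasing, and $\rho_v\ge\kappa$ exactly for hubs. Minimizing over $A$ and then over $B$ gives $B=[z]$ and
\begin{equation}\label{eq:slack}
\sigma(z)=\sum_v\min(d_v,z)-\sum_{v\le z}\big(d_v+\mathbf 1_{\{d_v\ge z\}}\big)=\sum_v\min(\rho_v,z)-\sum_{v\le z}\rho_v .
\end{equation}
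So if $\{\rho<z\}\subseteq A\subseteq\{\rho\le z\}$, then $\sigma(z)$ is the number of ones of $M$ in $A\times[z]^c$ plus the number of zeros in $A^c\times[z]$. It also follows from~\eqref{eq:slack} that
\begin{equation}\label{eq:tie}
d_{z+1}=z\quad\Longrightarrow\quad\sigma(z+1)=\sigma(z).
\end{equation}
Let $N(d)$ be the number of vertices of degree $d$. A pair $\{i,k\}$ is \emph{$K$-wide} if
\begin{itemize}
\item[(W1)] $\sigma(z)\ge K$ for all $z$ between $\rho_i$ and $\rho_k$, inclusive;
\item[(W2)] each $v\in\{i,k\}$ satisfies $\sigma(d_v-1)+N(d_v)\ge K$ if it is low, and $\sigma(d_v+2)+N(d_v)\ge K$ if it is a hub.
\end{itemize}

\paragraph{Trades.}
Let $e=\{i,k\}$ with $d_i\le d_k$. Divide $[n]\setminus e$ into the common neighbors $B_0$, the common non-neighbors $B_1$, and the remainder $U=U_e$. Put $s=s_e=|U|$, and let $t=t_e\le s/2$ be the number of neighbors of $i$ in $U$. The \emph{$e$-fiber} of a graph consists of the $\binom st$ graphs obtained by choosing these $t$ neighbors afresh and joining the rest of $U$ to $k$. This resampling is the Curveball trade~\cite{CBS}.

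Let $R_eg$ be $g$ minus its mean on the $e$-fiber, and put $H=\sum_eR_e$ and $\cH(g)=\ip{g}{Hg}$. It is proved in~\cite{OAI} that $H^2\succeq H$ for every graphical sequence and that the kernel of $H$ consists of the constants. Thus
\begin{equation}\label{eq:gap}
\Var(g)\le\cH(g).
\end{equation}
The following is our key lemma.

\begin{lemma}\label{lem:key}
For all $K\ge1$ and all $g$,
\[
K\sum_{e\text{ $K$-wide}}\|R_eg\|^2\le C\big(\ip{Lg}{Hg}+C_0\,\cE(g)\big),
\]
where $C_0$ is an absolute constant.
\end{lemma}

We prepare for its proof with four lemmas.

\subsection{One fiber}
Fibers with $t=0$ are single graphs and are ignored. On a fiber, norms refer to the conditional measure. Let $x_v$ indicate $v\sim i$. For $f\subseteq U$, the switching $T_{ef}$ transposes two coordinates.

We use the harmonic decomposition $g=g_0+\dots+g_t$ on a slice~\cite{Fil}. Its components lie in inequivalent irreducible representations of the permutations of $U$, and $\sum_f(I-T_{ef})g_j=j(s+1-j)g_j$. Write
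\[
g_1=\sum_v\gamma_vx_v\quad\text{with}\quad\sum_v\gamma_v=0,\qquad g_+=\sum_{j\ge2}g_j,\qquad \gamma(S)=\sum_{v\in S}\gamma_v .
\]
Let $D_f$ be the event that $T_{ef}$ moves the graph. Its probability $p=2t(s-t)/(s(s-1))$ is the same for all $f\subseteq U$. Put
\[
a_f(g)=\tfrac12(g-T_{ef}g),\qquad \varphi_f=\E[R_eg\mid D_f].
\]
Then $\|g_1\|^2=p|\gamma|^2/2$ and $\|a_{\{j,l\}}(g_1)\|^2=p(\gamma_j-\gamma_l)^2/4$.

Let $\cD_S(g)$ be the sum of $\|a_f(g)\|^2$ over $f\subseteq S$. Let $\cD_{\partial S}(g)$ be the sum over the set $\partial S$ of pairs in $U$ with exactly one vertex in $S$. Both are additive over the components $g_j$. A transposition within one side of $S$ is a product of three transpositions across, through any vertex on the other side. Averaging over that vertex gives the second of the inequalities
\begin{equation}\label{eq:cut}
s\|R_eg\|^2\le2\cD_U(g),\qquad \min(|S|,s-|S|)\,\|R_eg\|^2\le C\cD_{\partial S}(g).
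\end{equation}
The first follows from the eigenvalues. As $\sum_e\E\,\cD_U(g)=\cE(g)$, it implies $\cH\le\cE$.

Finally, let $\vartheta=4(t-1)(s-t-1)/(s-2)^2$, with $\vartheta=1$ if $s=2$.

\begin{lemma}\label{lem:slice}
For every $S\subseteq U$,
\[
\Phi_S:=\sum_{f\in\partial S}\big(\|a_f(g)\|^2-p\varphi_f^2\big)\ge\tfrac12p\gamma(S)^2+\tfrac14\vartheta\,\cD_{\partial S}(g_1)+\tfrac14\cD_{\partial S}(g_+).
\]
There is one exception. If $s=4$ and $t=|S|=2$, the last term is replaced by $g_+(S)^2$, where $g_+(S)$ is the value of $g_+$ when $i$ receives $S$.
\end{lemma}

\begin{proof}
The case $s=2$ is immediate. Only $g_1$ and $g_2$ contribute to $\varphi_f$. For $f=\{j,l\}$, the contribution of $g_1$ is $b(\gamma_j+\gamma_l)/2$, where $b=(s-2t)/(s-2)$ and $b^2=1-\vartheta$. Since $\sum_v\gamma_v=0$,
\[
X:=\tfrac p4\sum_{\partial S}(\gamma_j+\gamma_l)^2=\cD_{\partial S}(g_1)-p\gamma(S)^2 .
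\]
This settles $t=1$.

For $t\ge2$ write $g_2=\sum_{j<l}c_{jl}x_jx_l$, where $(c_{jl})$ is symmetric with zero diagonal and zero row sums. With $q=(t-1)(s-t-1)/((s-2)(s-3))$, its contribution to $\varphi_f$ is $-qc_{jl}$, and $\|a_f(g_2)\|^2=\frac{pq}4\sum_{v\notin f}(c_{jv}-c_{lv})^2$. The rows $c_j$ sum to zero, so
\[
\sum_{\partial S}|c_j-c_l|^2\ge(s-|S|)\sum_{j\in S}|c_j|^2+|S|\sum_{l\notin S}|c_l|^2\ge s\sum_{\partial S}c_{jl}^2 .
\]
Removing the coordinates $j,l$ leaves $s-2$ in place of $s$. Hence $p\sum_{\partial S}(qc_{jl})^2\le\frac{\vartheta}{s-3}\cD_{\partial S}(g_2)$. For $s\ge5$, Cauchy--Schwarz gives
\[
p\sum_{\partial S}\varphi_f^2\le\Big(\sqrt{(1-\vartheta)X}+\sqrt{\vartheta\cD_{\partial S}(g_+)/2}\Big)^2\le(1-\vartheta/4)X+\tfrac34\cD_{\partial S}(g_+),
\]
which proves the claim.

If $s=4$ and $t=2$, then $b=0$. The function $g_+$ takes values $u_1,u_2,u_3$, with sum zero, on the three splittings of $U$ into two pairs. For $f$ in the first splitting, $|a_f(g_+)|=|u_2-u_3|/2$ on $D_f$, and $\varphi_f=-u_1/2$. So $g_+$ contributes $\frac23\cD_{\partial S}(g_+)$ to $\Phi_S$ if $|S|$ is odd, and $2p\,g_+(S)^2$ if $|S|=2$.
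\end{proof}

\subsection{Expanding the mixed form}
For $r\notin e$, let $S_r$ be the set of neighbors of $r$ in $U$. If $r\in U$ and this set is empty, put $S_r=\{r\}$ instead. Define
\[
m_r=\min(|S_r|,s-|S_r|),\quad \alpha_r=\#\{v\in B_0\setminus\{r\}:v\not\sim r\},\quad \beta_r=\#\{v\in B_1:v\sim r\}.
\]
These are constant on the $e$-fiber, and $m_r=0$ implies $r\notin U$. For $f\subseteq U$, the symbols $s_f,t_f$ denote the values on $D_f$, which are also constant.

Call a nonnegative quantity attached to fibers \emph{controlled} if its expectation, summed over $e$, is at most $C(\ip{Lg}{Hg}+C_0\cE(g))$.

\begin{lemma}\label{lem:expand}
For a suitable $C_0$, the following are controlled:
\begin{itemize}
\item[(a)] $\cD_U(g)$ and $\sum_{f\subseteq U}t_f\|a_f(g)\|^2$;
\item[(b)] $\sum_r\Phi_{S_r}$;
\item[(c)] $\sum_r\frac{\alpha_r}{|S_r|+1}\cD_{S_r\setminus\{r\}}(g)$, and the same sum with $\beta_r$ and $U\setminus S_r$;
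\item[(d)] $\sum_r\frac{\alpha_r\beta_r}{s(m_r+1)}\cD_{\partial S_r}(g)$.
\end{itemize}
\end{lemma}

\begin{proof}
We expand $\ip{Lg}{R_eg}$. For $f$ disjoint from $e$, let $L_{e,f}$ be the sum of $I-T_{e'f}$ over the pairs $e'$ that meet $e$. Let $L'_{e,f}$ be the sum of $I-T$ over the two switchings that toggle both $e$ and $f$. Every switching that meets $e$ occurs in exactly one of these sums. Both operators preserve the parity of the number of edges between $e$ and $f$.

\emph{Odd parity.}
For each $r$, the switchings $T_{\{i,r\}f}$ and $T_{\{k,r\}f}$ together map $e$-fibers bijectively onto $e$-fibers. So do the two switchings in $L'_{e,f}$. Hence both operators commute with $R_e$, and both contributions are nonnegative. The contribution of $L_{e,f}$ is the energy of $R_eg$ along its switchings. Let $I_1$ be its total over $e$ and $f$.

\emph{Even parity.}
Let $E'$ average over the division of $U\setminus f$ between $i$ and $k$, and put $\psi_f=\frac12(I-E')(g+T_{ef}g)$. Then
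\[
R_eg=a_f+\psi_f+\varphi_f\mathbf 1_{D_f},
\]
except where one vertex of $e$ is joined to both vertices of $f$ and the other to neither. There none of the switchings under consideration applies. Both operators commute with $E'$ and $T_{ef}$, so $a_f$ and $\psi_f$ contribute nonnegatively. Let $I_2$ be the total of the terms $\ip{\psi_f}{L_{e,f}\psi_f}$, restricted to even parity.

Lemma~\ref{lem:slice}, summed over singletons $S$, gives $p\sum_f\varphi_f^2\le\cD_U(g)$. By Cauchy--Schwarz, the terms that pair $L'_{e,f}g$ with $\varphi_f$ therefore total at least $-C\cE(g)$.

Next, $L_{e,f}a_f=s_fa_f$. Put $W=\frac12L_{e,f}(g+T_{ef}g)$. What remains of the contribution of $L_{e,f}$ is
\begin{equation}\label{eq:amgm}
\E[s_fa_f^2+W\varphi_f;D_f]\ge\tfrac12\E[s_f(a_f^2-\varphi_f^2);D_f]+\tfrac12\E[s_fa_f^2-W^2/s_f;D_f].
\end{equation}

For the first term, $s_f-1$ counts the $r\notin e$ whose neighborhood separates the two vertices of $f$, provided that $r\in U$ is put in and out of its own neighborhood with weight $\frac12$ each. The constant $1$ is also a positive combination of indicators of sets $\partial S$. Since every $\Phi_S$ is nonnegative, the first terms total at least $\frac14\sum_e\E\sum_r\Phi_{S_r}$. This holds with either placement of $r$.

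\emph{Switchings that miss $e$.}
These commute with $R_e$, and each has two diagonals. Those with diagonal $f$ also commute with the projection $g\mapsto a_f(g)$, which is dominated by $R_e$. On $a_f$ of the $j$-th component in the $f$-fiber, the sum of $I-T$ over them acts as $j(s_f+1-j)-s_f$. This is at least $s_f-2$ for $j\ge2$. Together with the second terms of~\eqref{eq:amgm}, we thus obtain on each $f$-fiber at least
\begin{equation}\label{eq:fside}
\tfrac12\Big(s\cD_U(g)-\frac1s\sum_{e\subseteq U}\E[W^2;D_e]+(s-2)\cD_U(g_+)\Big).
\end{equation}
Here, and in the next two paragraphs, the notation refers to the $f$-fiber.

The form~\eqref{eq:fside} is permutation invariant, so we may treat $g_1$ and $g_+$ separately. On $D_e$, fixing the $t-1$ chosen vertices outside $e$ leaves $s-t+1$ graphs. Let $Y$ be $\frac12(g+T_{ef}g)$ minus the mean of $g$ over these graphs. Define $Y'$ likewise by fixing the unchosen vertices. Then $W=(s-t+1)Y+(t+1)Y'$. Numbers with sum zero satisfy $\sum_{j<l}(y_j+y_l)^2\le\sum_{j<l}(y_j-y_l)^2$. So $\sum_e\E[Y^2;D_e]\le\cD_U(g)$, and likewise for $Y'$. Hence $\sum_e\E[W^2;D_e]\le(s+2)^2\cD_U(g)$. We use this for $g_+$.

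For $g_1$ we have $W=(s-2t)\bar\gamma+\sum_{v\notin e}(2x_v-1)\gamma_v$, where $\bar\gamma$ is the mean of $\gamma$ on $e$. Given $D_e$, the last sum has mean at most $2|\bar\gamma|$ in absolute value, and variance at most $2|\gamma|^2$. Hence $\sum_e\E[W^2;D_e]\le((s-2t)^2+Cs)\cD_U(g_1)$. So~\eqref{eq:fside} is at least $(t/2-C)\cD_U(g)$.

This proves (a) and (b), and it shows that $I_1$ and $I_2$ obey the same bound.

\emph{Proof of (c).}
Let $a,b\in S_r\setminus\{r\}$ with $a\sim i$ and $b\sim k$, and let $v$ be counted by $\alpha_r$. The three switchings
\[
iv,rb\to ib,rv,\qquad kb,ra\to ka,rb,\qquad ia,rv\to iv,ra
\]
compose to $T_{e\{a,b\}}$, along which $g$ and $R_eg$ change equally. Each of the three occurs in $I_1$. Given $e$ and one step, the path is determined by the unused vertex among $a,b,v$. At that moment this vertex lies in $U$ and is adjacent to $r$, so there are at most $|S_r|+1$ choices. This gives the first sum. The second follows by complementing the graph.

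\emph{Proof of (d).}
Let $v$ be counted by $\alpha_r$ and $v'$ by $\beta_r$. The switching $iv,rv'\to iv',rv$ embeds the fiber in the event $D_{\{v,v'\}}$ of a new $e$-fiber, with parameters $s+2$ and $t+1$. Let $\tilde\psi$ be the pull-back of $\psi_{\{v,v'\}}$. The sum of $\|R_eg-\tilde\psi\|^2$ over $r,v,v'$ is controlled through $I_2$, and
\[
\cD_{\partial S_r}(g)\le2sm_r\|R_eg-\tilde\psi\|^2+2\cD_{\partial S_r}(\tilde\psi).
\]
Moreover, $a_f(\tilde\psi)$ is the average of $a_f(g)$ over the two graphs exchanged by $T_{e\{v,v'\}}$. Given the new fiber and $r$, there are at most $(m_r+1)(s+2)$ choices of $(v,v')$. The component $g_1$ of the new fiber therefore costs at most $Cp\,\cD_{\partial S_r}(g_1)$, and the component $g_+$ at most $C\cD_{\partial S_r}(g_+)$. In the new fiber $t\ge2$, so $p\le C\vartheta$, and (b) applies. If the new fiber has $s=4$, its component $g_+$ cancels in the average, so the exception in Lemma~\ref{lem:slice} does not matter.
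\end{proof}

\subsection{Using the slack}
For $B\subseteq U$ put
\[
\varsigma(B)=\sum_{r\notin e}\min\big(\alpha_r+|B\setminus S_r|,\ \beta_r+|S_r\setminus B|\big),\qquad \zeta_r=|S_r|+\beta_r-\alpha_r .
\]

\begin{lemma}\label{lem:wide}
There is an absolute $\delta>0$ such that the following holds if $e$ is $K$-wide and $2\le s\le\delta K$. Possibly after complementing all graphs, either
\begin{itemize}
\item[(i)] $\varsigma(B)\ge\delta K$ whenever $t\le|B|\le s-t$; or
\item[(ii)] $\varsigma(B)\ge\delta K$ whenever $t+1\le|B|\le\max(t+1,s-t)$, and at least $\delta K$ vertices $r$ have $\zeta_r\in\{t,t+1\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Complementation exchanges hubs with low vertices and preserves (W1) and (W2). The only further fact we use about hubs is $v\le d_v+1$, which holds in both graphs.

Suppose that $B$ violates (i). Put $B^*=B_0\cup B$ and $z=|B^*|=d_i-\mathbf 1_{\{i\sim k\}}+|B|-t$. Then $d_i-1\le z\le d_k$. Choosing the smaller term for each $r$ gives a set $A$ such that $(A,B^*)$ has at most $2\delta K$ defects in $G-e$. Let $P=A\cap B^*$ and $Q=[n]\setminus(e\cup A\cup B^*)$. Each pair in $P\times Q$ is a defect in one of its two orders, so $|P||Q|\le2\delta K$.

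Add $i$ and $k$ to $A$. Leaving one of them outside $B^*$ creates at most $|P|+Cs$ defects, and putting it inside creates at most $|Q|+Cs$. If $|P|,|Q|\le K/20$, then $\sigma(z)$, $\sigma(z+1)$ and $\sigma(z+2)$ are all below $K$. This contradicts (W1). Complementation exchanges $P$ and $Q$, so we may assume $|Q|>K/20$. Then $P=\varnothing$ and $\sigma(z)<K/2$.

With $O(\delta K)$ exceptions, the vertices of $Q$ have degree at least $z$, and those of $B^*$ have degree at least $z+|Q|-1$. So at least $z+K/40$ vertices have degree at least $z$. If $z\ge d_i$, then (W1) forces $z=d_i$ with $i$ a hub. Then $d_{z+1}=z$, and~\eqref{eq:tie} contradicts (W1). Hence $z=d_i-1$, which means that $i\sim k$ and $|B|=t$.

If $i$ is low, (W2) gives $K/2$ vertices of degree $z+1$. If $i$ is a hub, at most $z+1$ vertices have degree above $z+1$, so at least $K/50$ have degree $z$ or $z+1$. In both cases all but $O(\delta K)$ of these vertices lie in $B_1$, where $\zeta_r=d_r-|B_0|\in\{t,t+1\}$.

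The argument also shows that a violating set with $P$ large requires $i\not\sim k$. So no set of size between $t+1$ and $s-t$ violates the bound. If $s=2t$ and a set of size $t+1$ violates it, the same steps exclude all cases except $|P|>K/20$. In that case at least $n-3-z+K/40$ vertices have degree at most $z+2$. This contradicts the large degrees in $B^*$.
\end{proof}

The next lemma turns such lower bounds into a Poincar\'e inequality. Consider finitely many $0/1$ words on $\mathbb Z$, indexed by $r$, each equal to $1$ far to the left and $0$ far to the right. The \emph{anchor} $\zeta_r$ is the position such that the number $n_r$ of zeros up to $\zeta_r$ equals the number of ones after $\zeta_r$. An \emph{inversion} is a zero followed, anywhere later, by a one. For finitely supported $\gamma:\mathbb Z\to\mathbb R$ put
\[
\Gamma(z)=\sum_{y\le z}\gamma_y,\qquad V_r=\sum_{\text{inversions }(x,y)}(\gamma_x-\gamma_y)^2,\qquad \Xi=\sum_r\Big[V_r+\Big(\sum_{\text{ones }y}\gamma_y\Big)^2\Big].
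\]

\begin{lemma}\label{lem:words}
Suppose that $\sum_r\min(\#\text{zeros in }B,\ \#\text{ones outside }B)\ge K$ whenever $(-\infty,x_0]\subseteq B\subseteq(-\infty,x_1)$. Then $\sum_r\Gamma(\zeta_r)^2\le2\Xi$, and
\[
Z:=\sum_{x_0\le y\le x_1}\gamma_y^2\le C\big(\Xi/K+\Gamma(x_0-1)^2+\Gamma(x_1)^2\big).
\]
\end{lemma}

\begin{proof}
The $n_r$ zeros up to $\zeta_r$ form inversions with all $n_r$ ones after it. Cauchy--Schwarz gives the first claim. We also have
\begin{equation}\label{eq:ties}
\sum_{a>\zeta_r}\ \sum_{\text{ones }y>a}(\gamma_a-\gamma_y)^2+\sum_{a\le\zeta_r}\ \sum_{\text{zeros }y<a}(\gamma_a-\gamma_y)^2\le CV_r .
\end{equation}
Indeed, if $a$ is a one in the first sum, pass from $a$ to $y$ through a uniformly chosen zero up to $\zeta_r$. The second sum is symmetric.

For $J=[x,x']\subseteq[x_0,x_1]$, call a word \emph{inner} if $x\le\zeta_r<x'$. Let $\omega(J)$ count the inner words, and let $v(J)=\sum_{a\in J}(\gamma_a-\bar\gamma_J)^2$, where $\bar\gamma_J$ is the mean on $J$. We claim that if the intervals of a family overlap at most three times and satisfy $\omega(J)|J|\le K/8$, then
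\begin{equation}\label{eq:local}
\textstyle\sum_Jv(J)\le C\Xi/K .
\end{equation}

To see this, let $|J|\ge2$. Let $p_y$ count the words with $\zeta_r<x$ and a one at $y$, and let $h_y$ count those with $\zeta_r\ge x'$ and a zero at $y$. Put $\mu_y=h_y$ for $y\le x$, put $\mu_y=p_y$ for $y\ge x'$, and put $\mu_y=\min(p_y,h_y)$ in between. Take for $B$ the positions where $h_y$ was chosen. The hypothesis gives $K\le\sum_y\mu_y+\sum_{\text{inner}}(n_r+|J|)$.

If $\sum_y\mu_y\ge K/4$, then $Kv(J)\le4\sum_{a\in J}\sum_y\mu_y(\gamma_a-\gamma_y)^2$, and these terms occur in~\eqref{eq:ties}. Otherwise the inner words with $n_r\ge2|J|$ have $\sum n_r\ge K/4$. Such a word has at least $n_r/2$ zeros to the left of $J$ and $n_r/2$ ones to its right. These two sets are inverted with each other, and every $a\in J$ is inverted with one of them. So $n_rv(J)\le CV_r$. This proves~\eqref{eq:local}.

Now divide $[x_0,x_1]$ greedily, from the left, into maximal intervals $J_j=(z_{j-1},z_j]$ with $\omega(J_j)|J_j|\le K/48$. Write $\bar\gamma_j$ for the means. Every $J_j$ except the last contains the anchors of at least $cK/|J_j|$ words. Comparing $\Gamma$ with its values at these anchors, or at $x_1$ for the last interval, gives
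\[
\sum_j\frac{\Gamma(z_{j-1})^2+\Gamma(z_j)^2}{|J_j|}\le C(Z+Z'),\qquad Z':=\Xi/K+\Gamma(x_0-1)^2+\Gamma(x_1)^2 .
\]
By~\eqref{eq:local} and summation by parts,
\[
Z\le CZ'+C\sqrt{ZZ'}+\sum_j|\Gamma(z_j)|\,|\bar\gamma_{j+1}-\bar\gamma_j| .
\]
Let $l_j=\min(|J_j|,|J_{j+1}|)$. Call $z_j$ \emph{heavy} if it is the anchor of at least $K/(48l_j)$ words. Over the heavy $z_j$ we have $\sum\Gamma(z_j)^2/l_j\le CZ'$ and $\sum l_j(\bar\gamma_{j+1}-\bar\gamma_j)^2\le CZ$. For the other $z_j$, \eqref{eq:local} applies to the intervals $(z_j-l_j,z_j+l_j]$. Over them we thus have $\sum l_j(\bar\gamma_{j+1}-\bar\gamma_j)^2\le CZ'$, while $\sum\Gamma(z_j)^2/l_j\le C(Z+Z')$. Hence $Z\le CZ'+C\sqrt{ZZ'}$, and so $Z\le CZ'$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}
We must show that $K\|g_1\|^2$ and $K\|g_+\|^2$ are controlled on the fibers of wide pairs. By~\eqref{eq:cut} and (a), we may assume $s\le\delta K$. Complementation preserves $L$, $H$ and the quantities (a)--(d), up to the placement of $r$. So we may also assume that (i) or (ii) of Lemma~\ref{lem:wide} holds. Put
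\[
\tilde\alpha_r=\min(\alpha_r,\beta_r+|S_r|),\quad \tilde\beta_r=\min(\beta_r,\alpha_r+s-|S_r|),\quad w_r=\min(\alpha_r+s-|S_r|,\beta_r+|S_r|).
\]
Then $\sum_rw_r\ge\max_B\varsigma(B)\ge\delta K$. Estimates below for a single $r$ are understood to be summed over $r$. The pairs containing $r$, which are missing from (c), are paid for by $\cD_U(g)$.

\emph{Step 1: $g_+$, and $g_1$ when $\vartheta$ is not small.}
We claim that $w_r\|g_+\|^2$ and $\vartheta w_r\|g_1\|^2$ are controlled, with $g_+$ excepted when $s=4$ and $t=|S_r|=2$. Let $g'$ be $g_+$ or $\sqrt\vartheta\,g_1$. By symmetry assume $|S_r|\ge s/2$, so that $w_r\le m_r+\tilde\alpha_r$.

If $m_r=0$, use (c). Otherwise (b) and~\eqref{eq:cut} control $m_r\|g'\|^2$. Since $s\|g'\|^2\le C(\cD_{S_r}(g')+\cD_{\partial S_r}(g'))$, (b) and (c) control $\min(\alpha_r,s)\|g'\|^2$. If $\tilde\alpha_r>2s$, then $\beta_r\ge s$, and (d) controls $\alpha_r\|g'\|^2$. This proves the claim.

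Consider the exception. If $\alpha_r\beta_r\ge1$, then (d) still controls $w_r\|g_+\|^2$. The remaining exceptional vertices have $w_r=2$, and we are done unless all other vertices contribute less than $\delta K/2$ to $\sum_rw_r$. Then $cK$ of the remaining vertices share a set $S_r=S$, so (b) controls $Kg_+(S)^2$.

By Lemma~\ref{lem:wide}, $\varsigma(B)\ge\delta K$ for $B=S$ or for a $3$-set $B\supset S$. Vertices with $S_r=S$ and $\alpha_r=\beta_r=0$ contribute nothing to $\varsigma(B)$. So $cK$ of the remaining vertices all split $U$ in another way, or all have $S_r=U\setminus S$, or all have $\alpha_r+\beta_r\ge1$. Then (b), (a) or (c), respectively, controls $K$ times the square of a linear functional of $g_+$ that is independent of $g_+(S)$. As $g_+$ lies in a two-dimensional space, $K\|g_+\|^2$ is controlled.

It remains to control $Kp|\gamma|^2$ when $s\ge3$ and $t-1\le\eta s$, where $\eta$ is a small absolute constant.

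\emph{Step 2: the vertices outside $U$.}
We claim that
\begin{equation}\label{eq:outside}
p\,\tilde\alpha_r\sum_{v\in S_r}\gamma_v^2\qquad\text{and}\qquad p\,\tilde\beta_r\sum_{v\in U\setminus S_r}\gamma_v^2
\end{equation}
are controlled. We treat the first, writing $S=S_r$. The identity $|S|\sum_S\gamma_v^2=\sum_{\{j,l\}\subseteq S}(\gamma_j-\gamma_l)^2+\gamma(S)^2$, with (b) and (c), covers $\tilde\alpha_r\le2|S|$. If $S=U$, use (c). Otherwise $\beta_r\ge|S|$ and $m_r\ge1$, and (d) applies because $\sum_{\partial S}(\gamma_j-\gamma_l)^2\ge(s-|S|)\sum_S\gamma_v^2$.

\emph{Step 3: words.}
Place the vertices of $U$ at the positions $1,\dots,s$ as follows. The first $t-1$ and the last $t-1$ are chosen uniformly at random, and the others are ordered by decreasing degree. Put $\gamma=0$ outside $[1,s]$. The word of $r$ is the indicator of $S_r$ on $[1,s]$, with $\tilde\alpha_r$ zeros to the left and $\tilde\beta_r$ ones to the right. Its anchor is $\zeta_r$ truncated to $[0,s]$, and the sum in the hypothesis of Lemma~\ref{lem:words} is $\varsigma(B\cap U)$.

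The mean of $p\,\Xi$ over the random order is controlled, for the following reasons.
\begin{itemize}
\item The terms $\gamma(S_r)^2$ are covered by (b).
\item Inversions that involve an outside position are covered by~\eqref{eq:outside}.
\item A pair $f$ in the ordered part is inverted in at most $t_f+1$ words, which is covered by (a).
\item A given pair meets the random parts with probability at most $4(t-1)/s\le C\vartheta$, which is covered by (b).
\end{itemize}

Take $x_1=s-t+1$. Let $Z_0$ be $\Gamma(t-1)^2+\Gamma(x_1)^2$ plus the sum of $\gamma_y^2$ over the random parts. The mean of $Z_0$ is at most $C\eta|\gamma|^2$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
|\gamma|^2\le C(\Xi/K+Z_0).
\end{equation}
If $\varsigma([t])\ge\delta K/2$, this is Lemma~\ref{lem:words} with $x_0=t$. Otherwise we are in case (ii), and $\delta K/2$ words are anchored at $t$, or $\delta K/2$ at $t+1$.

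In the first case $\Gamma(t)^2\le C\Xi/K$. We take $x_0=t+1$ and use $\gamma_t=\Gamma(t)-\Gamma(t-1)$.

In the second case $\Gamma(t+1)^2\le C\Xi/K$, and $x_0=t+2$ bounds $\sum_{y>t+1}\gamma_y^2$. Since $\varsigma([t+1])-\varsigma([t])\ge\delta K/2$, at least $\delta K/2$ words have a zero at $t+1$ and a later one. Hence $\gamma_{t+1}^2\le C\Xi/K+2\max_{y>t+1}\gamma_y^2$. Finally, $\gamma_t=\Gamma(t+1)-\gamma_{t+1}-\Gamma(t-1)$. This proves~\eqref{eq:goal}. \qed

\section{Defect probability estimates}\label{sec:defect}

A \emph{cut} is a pair $(A,[z])$ where $z\le\kappa$ and $A$ is a set of low vertices with $\{\rho<z\}\subseteq A\subseteq\{\rho\le z+1\}$. We now regard its defects as unordered pairs. They are the edges from $A$ to $[z]^c$ and the non-edges from $[z]$ to $A^c$. If $A\subseteq\{\rho\le z\}$, there are at most $\sigma(z)$ of them. To bound the probability of a given set of defects from below, we need a notion of length.

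Give row $i$ of $M$ the \emph{position} $\rho_i$, and column $j$ the position $j-\frac12$. An entry $(i,j)$ is \emph{misplaced} if it is a one with $\rho_i<j$ or a zero with $\rho_i\ge j$. Diagonal entries are never misplaced.

A \emph{barrier} consists of integers $x_0<\dots<x_4$ and $n_1,n_2\ge300\log n$ with two properties:
\begin{itemize}
\item each open interval $(x_{q-1},x_q)$ contains the positions of at least $n_1$ rows and $n_2$ columns;
\item $\sigma(x_q)\le n_1n_2/100$ for $q=1,2,3$.
\end{itemize}
Define \emph{marks} $z_0=0<z_1<\cdots$ by letting $z_{l+1}\le\kappa$ be least such that $[z_l,z_{l+1}]$ contains a barrier, for as long as this is possible. The \emph{length} of an entry is the number of marks in the closed interval between the positions of its row and column. With $\ell=\lceil4\log_2n\rceil$, put
\[
\Lambda(G)=\sum_{\text{misplaced entries}}(\text{length}-\ell)_+ .
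\]

\begin{lemma}\label{lem:drift}
For every $u$ we have $\E[u^2\Lambda]\le C(\cE(u)+\|u\|^2)$.
\end{lemma}

\begin{proof}
We treat misplaced ones. Zeros are handled by exchanging $0$ with $1$ and left with right. For $h\le l$, let $X_{h,l}$ count the ones $(i,j)$ with $\rho_i\le z_h$ and $j>z_l$. The contribution of the ones to $\Lambda$ is $\sum_hX_{h,h+\ell}$. Let $\cE_l$ be the part of $\cE(u)$ from the switchings having a vertex whose row or column lies in $(z_l,z_{l+1})$. Then $\sum_l\cE_l\le8\cE(u)$. By iterating $\ell$ times and summing over $h$, it suffices to prove
\begin{equation}\label{eq:drift}
\E[u^2X_{h,l+1}]\le\tfrac12\E[u^2X_{h,l}]+C\cE_l+Cn^{-6}\|u\|^2 .
\end{equation}
Take a barrier in $[z_l,z_{l+1}]$. Fix $n_1$ rows in each of its first and third intervals, and $n_2$ columns in each of its second and fourth. Call a row $i$ with $\rho_i\le z_h$ \emph{crowded} if it has at least $n_2/4$ ones to the right of $x_1$. Call a column $j>z_{l+1}$ \emph{crowded} if it has at least $n_1/4$ ones in rows of position at most $x_3$.

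Suppose that the one $(i,j)$ is counted by $X_{h,l+1}$ and that neither of its lines is crowded. Choose a row $k$ from the third interval and a column $v$ from the second. As $\sigma(x_2)\le n_1n_2/100$, the switching $ij,kv\to iv,kj$ is valid for at least $n_1n_2/2$ choices. In the resulting graph, $(i,v)$ is counted by $X_{h,l}$ and $(k,j)$ by $\sigma(x_3)$. So that graph arises at most $X_{h,l}\,n_1n_2/100$ times. By $u^2\le2(Tu)^2+2(u-Tu)^2$, these entries contribute at most $\frac1{25}\E[u^2X_{h,l}]+C\cE_l$.

Now suppose that row $i$ is crowded. As $\sigma(x_1)\le n_1n_2/100$, some row $k$ of the first interval has at most $n_2/100$ ones to the right of $x_1$. Let $e=\{i,k\}$. Then at least $n_2/5$ vertices of $U_e$ lie to the right of $x_1$, and $i$ receives at least $95\%$ of them. Since $d_i\le d_k$, Hoeffding's inequality bounds the probability of this event by $n^{-10}$ on each $e$-fiber. On this event, row $i$ contributes at most $2s_e$ entries. On the fiber, the contribution to~\eqref{eq:drift} is thus at most $4s_e(\|R_eu\|^2+n^{-10}\|u\|^2)$. Apply~\eqref{eq:cut} and sum over $i$ and $k$. Crowded columns are compared with the fourth interval in the same way.
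\end{proof}

\begin{lemma}\label{lem:cost}
Consider cuts that increase in both coordinates, and let $Z$ be the set of all their defects in $G$. The probability that a uniform graph has the same defects as $G$ for all these cuts is at least
\[
\exp\big(-C\log^4n\,(|Z|\log n+\Lambda(G))\big).
\]
\end{lemma}

\begin{proof}
Toggle the pairs in $Z$, obtaining a matrix $M'$ and degrees $\bd'$. No realization of $\bd'$ has a defect for these cuts, so the probability is $|\cG(\bd')|/|\cG(\bd)|$. Let $\bd''$ be $\bd'$ in decreasing order, and put $\Theta=\ell|Z|+\Lambda(G)$. We show that every $G_0\in\cG(\bd)$ differs from some graph in $\cG(\bd'')$ in at most $C\Theta\log^3n$ pairs. Counting the possible differences then proves the lemma.

\emph{Step 1: the change of degrees.}
Let $\epsilon_v=d_v-d''_v$, so that $\sum_v|\epsilon_v|\le2|Z|$. Put $F(z)=\sum_{\rho_v\le z}\epsilon_v-\sum_{v\le z}\epsilon_v$. We claim that
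\begin{equation}\label{eq:flux}
\textstyle\sum_l|F(z_l)|\le C\Theta .
\end{equation}
By the definition of a cut, every toggled entry of $M$ is misplaced or has length at most $1$. With $\bd'$ in place of $\bd''$, the left side is at most the total length of the toggled entries, which is $O(\Theta)$.

At a mark $z$, sorting changes $\sum_{v\le z}d'_v$ by a sum of terms $d'_j-d'_v\ge0$ over disjoint pairs $v\le z<j$. Let $\lambda$ be the number of marks between the columns $v$ and $j$. If $\lambda\le10\ell$, bound the term by the number of toggled entries in the two columns. Each column is used in this way for $O(\ell)$ marks.

If $\lambda>10\ell$, the term is at most one more than the difference of the two column sums of $M'$. Consider a row with entries $(0,1)$ in the columns $(v,j)$. One of these two entries is misplaced and has length at least $\lambda/2$. Consider also a row positioned halfway through the marks. Either it has entries $(1,0)$, which cancels the extra one, or one of its two entries is misplaced with length at least $\lambda/2-2$. So the term is at most twice the number of misplaced entries of length at least $\lambda/3$ in the two columns. These entries are misplaced in $M$ as well, and one of length $\lambda'$ is used for $O(\lambda')$ marks. Rows are treated in the same way, which proves~\eqref{eq:flux}.

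\emph{Step 2: a closest matrix.}
Let $X$ be the matrix $M$ of $G_0$. Consider the $0/1$ matrices with the same diagonal and with off-diagonal row and column sums $\bd''$. Let $Y$ be one closest to $X$, and let $\Delta$ be the set of entries where they differ. Duality for minimum-cost flows gives an integer potential $\pi$ on rows and columns with the following properties off the diagonal:
\begin{itemize}
\item $Y_{ij}=1$ if $\pi(i)\ge\pi(j)+2$, and $Y_{ij}=0$ if $\pi(i)\le\pi(j)-2$;
\item on $\Delta$ we have $\pi(i)>\pi(j)$ if $Y_{ij}=1$, and $\pi(i)<\pi(j)$ if $Y_{ij}=0$.
\end{itemize}
Let $\phi(x)$ count the entries of $\Delta$ with exactly one line of potential at most $x$. By the second property, $\phi(x)$ is the sum of $\epsilon$ over the rows with $\pi\le x$, minus the sum over the columns with $\pi\le x$.

Divide the lines greedily into \emph{groups} by intervals of $\pi$. Close the current group at the first $x$ for which at least $\max(\phi(x),1)$ entries of $\Delta$ have both lines in it. A leftover last group contains no such entry. Let group $g$ have $R_g$ rows and $C_g$ columns, and let $\phi_g$ be the value of $\phi$ at its end. By minimality, the entries of $\Delta$ with a line in the first $g^*$ groups number at most
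\begin{equation}\label{eq:groups}
\textstyle3\sum_{g\le g^*}\phi_g+C|Z| .
\end{equation}
Let $A_g$ and $B_g$ be the rows and columns of the first $g$ groups, and let $b_g=|B_g|$. Since $\phi_g\le R_gC_g$, the pair $(A_g,B_g)$ has at most $(R_g+R_{g+1})(C_g+C_{g+1})$ defects in $G_0$.

Every closed group has a row and a column. So two rows, or two columns, that are ten or more groups apart have strictly ordered sums in $Y$. As $\bd''$ is sorted, their positions are weakly in the order of their groups.

\emph{Step 3: many groups force a barrier.}
Let $N=2\lceil300\log n\rceil$. Divide the closed groups into \emph{segments} of $g_0$ consecutive groups, where $g_0=O(\log^3n)$ is large enough. What is left forms a last, incomplete segment. By the pigeonhole principle, each complete segment has $24N+13$ indices $g$ with $R_g+R_{g+1}\in[a,2a)$ and $C_g+C_{g+1}\in[b,2b)$, for some $a$ and $b$. Choose $g(0)<\dots<g(12)$ among them such that there are at least $Na$ rows and $Nb$ columns between consecutive ones.

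Put $x_q=b_{g(3q)}$, so that $\sigma(x_q)\le4ab$. Consider a row between $g(3q+1)$ and $g(3q+2)$ whose position is outside $(x_q,x_{q+1})$. It has at least $Nb-1$ defects for $(A_g,B_g)$ at one of these two indices. So at least $Na/2$ rows lie in $(x_q,x_{q+1})$, and we have a barrier with $n_1=Na/2$ and $n_2=Nb$.

Let $b^{(q)}$ be the number of columns in the first $q$ segments. We have shown that $[b^{(q-1)},b^{(q)}]$ contains a barrier, and that some row of segment $q$ has its position inside this interval. If $b^{(q)}\le\kappa$, there is thus a mark $y_q\in(b^{(q-1)},b^{(q)}]$. By the ordering from Step~2, for $g$ in segment $q$ the pairs $(A_g,B_g)$ and $(\{\rho\le y_q\},[y_q])$ differ only in lines of the segments $q-2,\dots,q+2$. So $\phi_g$ is at most $|F(y_q)|$ plus the sum of $|\epsilon|$ over those lines.

All hub columns and all low rows lie in the complete segments with $b^{(q)}\le\kappa$ or in the next three segments. In those three, $\phi_g\le4|Z|$. By~\eqref{eq:flux} and~\eqref{eq:groups}, $\Delta$ has $O(g_0\Theta)$ entries in hub columns or low rows. Every other entry is the transpose of such an entry, and $Y^{\mathsf T}$ is also a closest matrix. Hence $|\Delta|=O(g_0\Theta)$.

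\emph{Step 4: rounding.}
We round $(Y+Y^{\mathsf T})/2$ as in~\cite{FHM}. The pairs of value $\frac12$ form a graph with even degrees and with an even number of edges, at most $|\Delta|$. Round alternately along an Euler tour of each component. A component with an odd number of edges leaves an error $\pm1$, with a sign of our choice, at one vertex. Pair up these vertices, toggle each such pair, and choose the signs to compensate. The result lies in $\cG(\bd'')$ and differs from $G_0$ in at most $2|\Delta|$ pairs.
\end{proof}

\section{Proof of Theorem~\ref{thm:lsi}}\label{sec:lsi}

Given the defects of a cut $(A,[z])$, only the pairs between $A$ and $[z]$ and the pairs outside $A\cup[z]$ are undetermined. They form two independent \emph{pieces}. Each piece is a uniform simple graph with prescribed degrees. For the first piece, make $[z]$ a clique and $A$ independent, a structure that its degrees then force. The switchings of the pieces are distinct switchings of the whole graph.

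A \emph{round with threshold $K$} is the following operation. Among the cuts with $A\subseteq\{\rho\le z\}$, the size $|A|+z$ takes every value from $0$ to $n$. Fix such a cut $(A,[z^*])$ of size $\lfloor n/2\rfloor$. If $\sigma(z^*)<K$, reveal its defects and set both pieces aside.

Otherwise let $z^-<z^*$ be largest with $\sigma(z^-)<K$. It exists because $\sigma(0)=0$. Let $z^+\in(z^*,\kappa]$ be smallest with $\sigma(z^+)<K$, if there is one. Reveal the defects of the following cuts:
\begin{itemize}
\item $(\{\rho\le z^-\},[z^-])$;
\item $(\{v\text{ low}:\rho_v\le z^-+1\},[z^-])$, if fewer than $K$ low vertices have degree $z^-+1$;
\item $(\{\rho<z^+\},[z^+])$, if $z^+$ exists.
\end{itemize}
The second cut, if used, determines all pairs at the low vertices of degree $z^-+1$, and we discard those vertices. Set aside the piece inside the first cut and the piece outside the third. What remains is the \emph{active piece}.

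If $z^+$ exists, the active piece joins the hubs in $(z^-,z^+]$ to low vertices with degrees in $(z^-,z^+)$. Otherwise it is the graph induced on all remaining vertices. A round reveals at most $4K$ pairs, and the pieces set aside have at most $\lceil n/2\rceil$ vertices.

\begin{lemma}\label{lem:active}
Every pair that has a nontrivial trade in the active piece is $K$-wide for $\bd$.
\end{lemma}

\begin{proof}
Let $\mathcal J=(z^-,z^+)$, or $\mathcal J=(z^-,\kappa]$ if there is no $z^+$. Then $\sigma\ge K$ on $\mathcal J$. This gives (W1) for two low vertices. It also gives (W2) for low vertices, by the rule for the second cut.

Passing from $(A,B)$ to $(B^c,A^c)$ shows that
\[
\sigma(y)\le\sigma(z)\qquad\text{whenever}\qquad \#\{\rho>z\}\le y\le\#\{\rho\ge z\}.
\]
For two hubs $k<i$ and $\rho_i\le z\le\rho_k$, we can choose $y\in[k,i-1]\subseteq\mathcal J$. A hub $k$ trades with a low vertex only if there is no $z^+$. Then the relevant $z\le\kappa$ lie in $\mathcal J$, and for $\kappa<z\le\rho_k$ we can choose $y\in[k,\kappa]$. So (W1) holds.

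For a hub $v$, take $z=\rho_v+1$ and move some of the rows with $\rho=\rho_v$ out of $A=\{\rho<z\}$, at a cost of one each. This shows that $\sigma(v-1)$ and $\sigma(v)$ are both at most $\sigma(d_v+2)+N(d_v)$. One of $v-1$ and $v$ lies in $\mathcal J$, so (W2) holds.
\end{proof}

We run rounds $j=1,\dots,J$ with thresholds $K_j=2^{j/\ell}$. Each acts on the active piece left by the previous round, with that piece's own degree sequence. Take $J=O(\log^2n)$ least with $K_J>n^2$, so that no active piece remains at the end.

Let $Y_j$ be the list of defects revealed up to round $j$, and put $Y=Y_J$. Let $\cF_j$ be generated by $Y_j$ and the contents of the pieces set aside up to round $j$. Put $Q_ju=u-\E[u\mid\cF_j]$. Conditioning may leave the active piece with very little slack of its own. The next lemma overcomes this by using $\ell$ consecutive rounds.

\begin{lemma}\label{lem:boot}
For $\ell\le j\le J$ and every $u$, we have $\|Q_ju\|^2\le C\log^3n\;\cE(u)/K_j$.
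\end{lemma}

\begin{proof}
Let $\cE^{(l)}$ and $\cH^{(l)}$ be the forms $\cE$ and $\cH$ of the active piece after round $l$, averaged over $\cF_l$. Put $K'=K_j/\log^3n$. Suppose that for some $l\in(j-\ell,j]$, $a\le1$ and $b\ge1$,
\begin{equation}\label{eq:boot}
\|Q_ju\|^2\le b\big(\cE^{(l)}(u)/K'+a\cH^{(l)}(u)\big)\qquad\text{for all }u.
\end{equation}
By~\eqref{eq:gap}, this holds for $l=j$ with $a=b=1$.

On each atom of $\cF_{l-1}$, let $L$ and $H$ be the operators of the active piece, and put $\mathsf A=L/K'+aH/2$. Let $q=\ip{u}{\mathsf Au}$ and $\lambda=\log^2n$. Let $v$ be the projection of $u$ on the eigenspaces of $\mathsf A$ with eigenvalue at most $\lambda$. Then
\[
\|u-v\|^2\le q/\lambda,\qquad \cE^{(l)}(v)\le\cE^{(l-1)}(v)\le K'q,\qquad \frac{2a}{K'}\ip{Lv}{Hv}\le\|\mathsf Av\|^2\le\lambda q .
\]
Each fiber of the smaller piece lies in a fiber of the larger one. Since $K_l\ge K_j/2$, Lemmas~\ref{lem:key} and~\ref{lem:active} give
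\[
a\cH^{(l)}(v)\le C\lambda qK'/K_j=Cq/\log n .
\]
Apply~\eqref{eq:boot} to $v$ and use the triangle inequality. This yields $\|Q_ju\|^2\le b(1+C/\log n)q$, which is~\eqref{eq:boot} for $l-1$ with $a$ halved. After $\ell$ steps, $b\le C$ and $a\le n^{-4}$. The lemma follows because $\cH\le\cE$.
\end{proof}

\begin{lemma}\label{lem:weak}
Let $\E w=0$ and $x\ge1$. If the event $\mathcal A$ is determined by $Y$ and $\Prob(\mathcal A)\le e^{-x}$, then
\[
\E[w^2;\mathcal A]\le C\log^9n\;\cE(w)/x .
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:gap}, $\|w\|^2\le\cE(w)$. Let $P_j$ be the probability of the observed value of $Y_j$. Let $\Lambda_l$ be the value of $\Lambda$ for the piece on which round $l$ acts. Lemma~\ref{lem:cost}, applied in each round, gives
\[
\log(1/P_j)\le C_1K_j\log^6n+C\log^4n\sum_{l\le j}\Lambda_l .
\]
Choose the largest $j\le J$ with $C_1K_j\log^6n\le x/4$. If there is no such $j\ge\ell$, then $x=O(\log^6n)$ and the claim is trivial.

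Let $\mathcal B=\{P_j<e^{-x/2}\}$. Markov's inequality and Lemma~\ref{lem:drift}, applied on the atoms of each $\cF_{l-1}$, give $\E[w^2;\mathcal B]\le C\log^6n\,\cE(w)/x$. Later rounds depend only on $Y_j$ and the active piece. So outside $\mathcal B$ we have $\Prob(\mathcal A\mid\cF_j)=\Prob(\mathcal A\mid Y_j)\le e^{-x/2}$. Consequently,
\[
\E[w^2;\mathcal A\setminus\mathcal B]\le2\|Q_jw\|^2+2e^{-x/2}\|w\|^2 .
\]
If $j=J$, then $Q_jw=0$. Otherwise $K_j\ge cx/\log^6n$, and Lemma~\ref{lem:boot} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lsi}]
Let $\chi(n)$ be the least constant such that $\Ent(u^2)\le\chi(n)\cE(u)$ for all degree sequences on at most $n$ vertices. Then $\chi(3)=0$. We may assume $u\ge0$.

Given $Y$, the graph consists of independent pieces with at most $\lceil n/2\rceil$ vertices each. Put $v=\E[u^2\mid Y]^{1/2}$. The chain rule and tensorization of entropy give
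\[
\Ent(u^2)\le\chi(\lceil n/2\rceil)\,\cE(u)+\Ent(v^2).
\]
Let $w=u-\E u$ and $y=v-\E v$. Then $|v-\E u|\le\E[w^2\mid Y]^{1/2}$. Hence $\|y\|\le\|w\|$ and $y^2\le2\E[w^2\mid Y]+2\|w\|^2$.

Rothaus' inequality~\cite{Rot} states that $\Ent(v^2)\le\Ent(y^2)+2\|y\|^2$. The event $\mathcal A_x=\{y^2>e^x\|y\|^2\}$ is determined by $Y$ and has probability at most $e^{-x}$. It is therefore empty for $x>n^2$. By Lemma~\ref{lem:weak},
\[
\Ent(y^2)\le\|y\|^2+\int_1^{n^2}\E[y^2;\mathcal A_x]\,dx\le C\log^{10}n\;\cE(u).
\]
Thus $\chi(n)\le\chi(\lceil n/2\rceil)+C\log^{10}n$, and $\chi(n)\le C\log^{11}n$.
\end{proof}

\section{Proof of Theorem~\ref{thm:mix}}\label{sec:mix}

A lazy reversible chain with log-Sobolev constant $\alpha$, spectral gap $\lambda$ and smallest stationary probability $\pi_*$ satisfies
\[
t_{\rm mix}(\varepsilon)\le C\big(\alpha^{-1}\log\log(e^2/\pi_*)+\lambda^{-1}\log(1/\varepsilon)\big);
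\]
see~\cite{DSC}. Here $\alpha^{-1}\le Cm^2\log^{11}n$ by Theorem~\ref{thm:lsi}, and $\lambda^{-1}\le Cm^2$ by~\eqref{eq:gap}. Since $\pi_*\ge2^{-n^2}$, the upper bound follows.

For the lower bound let $n=4k$. Take a clique $a_1,\dots,a_{2k}$ and an independent set $b_1,\dots,b_{2k}$. For each $i\le k$, join $b_{2i-1}$ and $b_{2i}$ to $a_1,\dots,a_{2i-2}$, and match them with $a_{2i-1}$ and $a_{2i}$. The pairs $(\{b_1,\dots,b_{2i}\},\{a_1,\dots,a_{2i}\})$ have no defects in this graph, and hence none in any realization of its degrees. So the realizations are exactly the $2^k$ choices of the matchings, and each matching is changed with probability $1/(2m(m-1))$ per step. This is a lazy walk on a hypercube, which needs $cm^2\log n$ steps to mix. \qed

\section{Conclusion}\label{sec:conc}

We have shown that $m^2$ times a power of $\log n$ steps of the switch chain produce a nearly uniform simple graph, whatever the degrees and the starting graph. The factor $m^2$ cannot be improved. The exponent $12$ has not been optimized, and we expect the true worst case to be of order $m^2\log n$.

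Our bound is sharp in the worst case only. For bounded degrees, order $m\log m$ steps suffice~\cite{Rob}. Lemma~\ref{lem:key} suggests that the mixing time of an individual degree sequence can be read off from its Erd\H{o}s--Gallai slack. It would also be interesting to know whether non-uniform proposal rates give a sampler that runs in nearly linear time for every degree sequence.

\end{document}
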